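\documentclass{amsproc}
\usepackage{amssymb,mathrsfs}

\newcommand{\BA}{\mathbb{A}} \newcommand{\BQ}{\mathbb{Q}} \newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}} \newcommand{\BH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}} \newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ad}{\mathrm{ad}\,} \newcommand{\diag}{\mathrm{diag}}
\newcommand{\CE}{\mathcal{E}} \newcommand{\CF}{\mathcal{F}} \newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}} \newcommand{\CP}{\mathcal{P}} \newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Mass Equidistribution in Half-Integral Weight]{On Mass Equidistribution for Half-Integral Weight Newforms of Large Prime Level}
\author{Claude}
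\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass of the newforms of fixed half-integral weight, level $4q$ and character $(\frac{4q}{\cdot})$ in Kohnen's plus space, as the prime $q$ grows. Without any unproved hypothesis, we show that it equidistributes for all but $(\log q)^{O(1)}$ of these forms, and for every form whose Shimura lift $f$ satisfies $L(1,\ad f)\geqslant(\log q)^{-\delta}$. We also show that subconvexity implies equidistribution for all of them, as it does in integral weight. The main step transfers equidistribution from $f$ to the form of half-integral weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Holowinsky and Soundararajan \cite{HS} proved that the mass of a holomorphic Hecke eigenform on $\SL_2(\BZ)$ equidistributes as the weight grows. The analogue for growing level was conjectured by Kowalski, Michel and VanderKam \cite{KMV}. It was proved by Nelson \cite{Nelson} for square-free levels and by Nelson, Pitale and Saha \cite{NPS} in general. These proofs rest on two facts:
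\begin{itemize}
\item[(1).] The Weyl sums of the problem are given by triple product $L$-values;
\item[(2).] The Fourier coefficients are multiplicative.
\end{itemize}

Neither is available in half-integral weight. Lester and Radziwi\l\l\ \cite{LR} proved equidistribution on $\Gamma_0(4)\backslash\BH$, for growing weight or eigenvalue, under the Generalized Riemann Hypothesis. They estimate shifted convolution sums in absolute value through Waldspurger's formula \cite{Wald}. For growing prime level we know of no earlier unconditional result, nor of a proof that subconvexity would suffice.

\subsection{Motivation}

Kohnen's form of Waldspurger's formula \cite{Kohnen2} gives the product of two Fourier coefficients, sign included, as a sum of cycle integrals of the Shimura lift $f$. A shifted convolution sum is therefore a \emph{linear} functional of $f$. We identify this functional as the integral of $f$ against a fixed metaplectic kernel, twisted in one variable by the Legendre symbol modulo $q$. The Cauchy--Schwarz inequality bounds the integral by $O(1)$. Amplification in the twisted variable does better as soon as the mass of $f$ itself equidistributes.

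The closest earlier work is that of Bir\'o \cite{Biro}. He proved, for Maass forms of level $4$, that in a triple product of forms of weights $\frac12,\frac12,0$ the observable and the Shimura lift can exchange roles. Our Theorem \ref{thm:formula} is an exchange of this kind at prime level. The amplification follows the method of Venkatesh \cite{Venkatesh} for triple products.

\subsection{Mass equidistribution in prime level}

Fix an integer $k\geqslant1$ and put $\kappa=k+\frac12$. For an odd prime $q$, let $\CF_q$ be the set of normalized newforms of weight $2k$ on $\Gamma_0(q)$. It has $\asymp q$ elements when $q$ is large. To $f\in\CF_q$ corresponds a newform $g$ in the plus space $S_\kappa^+(\Gamma_0(4q))$, unique up to scalars \cite{Kohnen1}. Put
\[
g^*=q^{1/4-k/2}\,g|U_q .
\]
The forms $g^*$ are the newforms in the plus space of level $4q$ and character $(\frac{4q}{\cdot})$.

Write $Y_0(N)=\Gamma_0(N)\backslash\BH$. Let $\mu_f$ be the image of $y^{\kappa}|g^*|^2\,dx\,dy/y^2$ under the natural map $Y_0(4q)\to Y_0(4)$, scaled to have total mass one. Let $\mu$ be the hyperbolic probability measure on $Y_0(4)$.

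\begin{thm}\label{thm:main}
There are absolute constants $\delta,B>0$ and subsets $\mathcal X_q\subset\CF_q$ with $\#\mathcal X_q\ll(\log q)^B$ such that the following holds. We have $\mu_f\to\mu$ weakly along any sequence of forms $f\in\CF_q$, $q\to\infty$, each of which satisfies
\[
f\notin\mathcal X_q\qquad\text{or}\qquad L(1,\ad f)\geqslant(\log q)^{-\delta}.
\]
\end{thm}

\begin{thm}\label{thm:sub}
Suppose that there are $A,\theta>0$ such that
\[
L(1/2,\ad f\times\sigma)\ll C(\sigma)^Aq^{1-\theta},\qquad L(1/2,\ad f\otimes\chi)\ll C(\chi)^Aq^{1/2-\theta}
\]
for all $f\in\CF_q$, all cuspidal representations $\sigma$ of $\PGL_2$ and all unitary Hecke characters $\chi$ that are unramified at $q$. Here $C$ is the analytic conductor. Then $\mu_f\to\mu$ along every sequence with $q\to\infty$.
\end{thm}

Theorem \ref{thm:main} falls short of equidistribution for every newform. The inequality $L(1,\ad f)\geqslant(\log q)^{-\delta}$ is expected for all $f$ once $q$ is large, but only $L(1,\ad f)\gg1/\log q$ is known. We do not treat the natural image of the mass of $g$ itself, nor the weight aspect.

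\subsection{Structure of the paper}

The shifted convolution sum and the period are defined in \S\ref{sec:def}. Kohnen's results are recalled and slightly extended in \S\ref{sec:Kohnen}. The comparison of the two quantities and the bound for the period are stated in \S\ref{sec:statement}. We collect estimates for $f$ in \S\ref{sec:f} and carry out the amplification in \S\ref{sec:amp}. The theorems of \S\ref{sec:statement} are proved in \S\ref{sec:proofs}, and Theorems \ref{thm:main} and \ref{thm:sub} are deduced in \S\ref{sec:QUE}.

\subsection*{Notation}
Let $\lambda(n)$ be the Hecke eigenvalues of $f$, normalized so that Deligne's bound reads $|\lambda(p)|\leqslant2$. Put $L_f=L(1,\ad f)$. Petersson norms are taken with probability measures, so that $\|f\|^2\asymp L_f$. The Hilbert symbol is $(\cdot,\cdot)_v$. The letter $A$ denotes a large absolute constant, not always the same. Implied constants may depend on $k$ and on fixed test data, but never on $q$ or $f$. The prime $q$ is large in terms of the fixed data.

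\subsubsection*{Groups}
Let $H=\SL_2$ and $[H]=H(\BQ)\backslash H(\BA)$. Put
\[
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad a(y)=\diag(y^{1/2},y^{-1/2})\in H(\BR),\qquad \gamma=\begin{pmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{pmatrix}.
\]
We realize the metaplectic cover $\widetilde H(\BQ_v)$ as $H(\BQ_v)\times\{\pm1\}$ with Kubota's cocycle, as in \cite{Gelbart}. Then $(\gamma,1)(n(x),1)=(\gamma n(x),1)$, and $H(\BQ)$ embeds in $\widetilde H(\BA)$ by $\gamma\mapsto\prod_v(\gamma,1)$. For odd $p$ the cover splits over $H(\BZ_p)$ by $\gamma\mapsto(\gamma,s_p(\gamma))$, where
\[
s_p(\gamma)=\leg{\gamma_4}{p}^{v_p(\gamma_3)}\ \text{ if }0<|\gamma_3|_p<1,\qquad s_p(\gamma)=1\ \text{ otherwise.}
\]
Let $K(M)\subset H(\widehat\BZ)$ be the principal congruence subgroup. For $8\mid M$ we regard it as a subgroup of $\widetilde H(\BA)$.

\subsubsection*{Measures and norms}
We give $[H]$ its invariant probability measure. Let $\CH$ be the space of genuine $L^2$ functions on $H(\BQ)\backslash\widetilde H(\BA)$. We write $\|u\|_A$, resp.\ $\|u\|_{A,\infty}$, for the sum of the $L^2$ norms, resp.\ sup norms, of the derivatives of $u$ of order at most $A$ along $H(\BR)$.

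\subsubsection*{The cusp}
For $Y\geqslant4$, let $\CR_Y\subset[H]$ consist of the points $n(t)a(y)\mathbf k$ with $t\in\BQ\backslash\BA$, $Y/2\leqslant y\leqslant2Y$ and $\mathbf k\in\mathrm{SO}_2(\BR)H(\widehat\BZ)$. We call $y$ the height. In these coordinates the measure is a constant times $dt\,y^{-2}dy\,d\mathbf k$. For $\alpha\in\BQ$ we put
\[
u_\alpha(x)=\int_{\BQ\backslash\BA}u(n(t)x)\psi(-\alpha t)\,dt,
\]
with $\psi$ the standard character.

\section{Definition of Two Quantities}\label{sec:def}

\subsection{The sum $\CS_f(h,W)$}

Normalize $g$ to have norm one and real coefficients, and write
\[
g(z)=\sum_{n\geqslant1}c(n)n^{k/2-1/4}e(nz),\qquad g^*(z)=\sum_{n\geqslant1}c(qn)n^{k/2-1/4}e(nz).
\]
Fix $h\geqslant1$, and let $\Sigma$ consist of $\infty$ and the primes dividing $2h$. A \emph{weight} is a product $W=W_\infty W_{\rm fin}$, where $W_\infty\in C_c^\infty(0,\infty)$ and $W_{\rm fin}$ is locally constant with compact support in $\prod_{p\mid2h}(\BZ_p\smallsetminus\{0,-h\})$. Define
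\begin{equation}\label{eq:S}
\CS_f(h,W)=\frac1q\sum_{q\,\nmid\,n}c(n)c(n+qh)W(n/q).
\end{equation}

\subsection{The period $\CI_f(\phi)$}

Let $\varphi=\varphi_f$ be the function on $[H]$ attached to $f/\|f\|$. For a genuine function $u$ fixed by $H(\BZ_q)$, put
\[
w_qu(x)=\frac1{\sqrt q}\sum_{j\bmod q}\leg jq u\big(x\,n(j/q)_q\big).
\]
This operator multiplies each character of $q^{-1}\BZ_q/\BZ_q$ by a normalized Gauss sum. Hence
\begin{equation}\label{eq:w}
\|w_qu\|\leqslant\|u\|.
\end{equation}
It commutes with translations at all places other than $q$.

A \emph{test function} is a genuine $\phi\in C_c^\infty(\widetilde H(\BA))$ whose component at each $p\notin\Sigma$ is supported over $H(\BZ_p)$ and equals $(\gamma,\zeta)\mapsto\zeta s_p(\gamma)$ there. Put $K_\phi(x,x')=\sum_{\gamma\in H(\BQ)}\phi(x^{-1}\gamma x')$, and define
\begin{equation}\label{eq:I}
\CI_f(\phi)=\int_{[H]}\varphi(x)\,\big(w_qK_\phi(x,\cdot)\big)(x)\,dx .
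\end{equation}
The integral converges absolutely because $\varphi$ decays rapidly.

\section{Results on Fourier Coefficients \`a la Kohnen}\label{sec:Kohnen}

For a discriminant $\Delta>0$, let $\mathcal Q_\Delta$ be the set of integral binary forms $Q=[Q_1,Q_2,Q_3]$ of discriminant $\Delta$ with $q\mid Q_1$. Let $C_Q$ be the oriented geodesic of $Q$, taken modulo its stabilizer in $\Gamma_0(q)$. Put
\[
\mathrm{Per}(Q)=\|f\|^{-1}\Delta^{(1-k)/2}\int_{C_Q}f(z)Q(z,1)^{k-1}dz .
\]
This is unchanged when $Q$ is multiplied by a positive integer. For a fundamental discriminant $D_0$ such that $\Delta/D_0$ is a discriminant, let $\omega_{D_0}$ be the genus character. Thus $\omega_{D_0}(Q)=(\frac{D_0}{r})$ if $Q$ represents an integer $r$ prime to $D_0$, and $\omega_{D_0}(Q)=0$ if it represents none.

\begin{thm}[Kohnen \cite{Kohnen1}, {\cite[Theorem 3]{Kohnen2}}]\label{thm:Kohnen}
Let $D_0$ and $D'$ be discriminants of sign $(-1)^k$, with $D_0$ fundamental.

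{\rm(1).} For $m$ prime to $q$,
\[
c(|D_0|m^2)=c(|D_0|)\sum_{e\mid m}\mu(e)\leg{D_0}{e}e^{-1/2}\lambda(m/e).
\]
For $p\nmid2q$ and all $n$,
\[
c(np^2)=\Big(\lambda(p)-\leg{(-1)^kn}{p}p^{-1/2}\Big)c(n)-c(n/p^2).
\]

{\rm(2).} The Atkin--Lehner involution at $q$ exchanges $y^\kappa|g|^2$ and $y^\kappa|g^*|^2$.

{\rm(3).} With a constant $C_k$ depending only on $k$, and with $\Delta=D_0D'$,
\[
c(|D_0|)c(|D'|)=C_k\|f\|^{-1}\Delta^{-1/4}\sum_{Q\in\mathcal Q_\Delta/\Gamma_0(q)}\omega_{D_0}(Q)\,\mathrm{Per}(Q).
\]
\end{thm}

We need (3) when neither discriminant is fundamental.

\begin{lem}\label{lem:Kohnen}
Let $m$ be prime to $2qD'$, and put $\Delta=D_0m^2D'$. For $Q\in\mathcal Q_\Delta$, let $e$ be the largest divisor of the content of $Q$ composed of primes dividing $m$. Put $\chi(Q)=(\frac{D'}e)\,\omega_{D_0}(Q/e)$. Then
\[
c(|D_0|m^2)c(|D'|)=C_k\|f\|^{-1}\Delta^{-1/4}\sum_{Q\in\mathcal Q_\Delta/\Gamma_0(q)}\chi(Q)\,\mathrm{Per}(Q).
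\]
\end{lem}

\begin{proof}
We use Dirichlet convolution on the integers $l\mid m^\infty$. Put $\chi_0=(\frac{D_0}\cdot)$, $\chi'=(\frac{D'}\cdot)$ and $\Lambda(l)=l^{1/2}\lambda(l)$. Let $R(l)$ be the sum of $\omega_{D_0}(Q)\mathrm{Per}(Q)$ over the classes of discriminant $D_0D'l^2$ whose content is prime to $m$. Parts (1) and (3) of Theorem \ref{thm:Kohnen}, the latter for the pair $(D_0,D'l^2)$, give
\[
R*\chi_0=R(1)\,\Lambda*\mu\chi'.
\]
Hence $R*\chi'=R(1)\,\Lambda*\mu\chi_0$. At $l=m$ this is the assertion.
\end{proof}

\section{The Period Formula}\label{sec:statement}

The two theorems of this section are proved in \S\ref{sec:proofs}.

\subsection{Comparison of the sum with the period}

\begin{thm}\label{thm:formula}
Given $h$ and $W$, there are finitely many test functions $\phi_i$, independent of $q$ and $f$, such that
\[
\CS_f(h,W)\ll L_f^{-1/2}\Big(\sum_i|\CI_f(\phi_i)|+q^{-1/3}\Big).
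\]
\end{thm}

\subsection{Bounds for the period}

Put $\CE_f=(\log q)^{-\delta_0}/L_f$, where $\delta_0>0$ is the absolute constant of Proposition \ref{prop:f}.

\begin{thm}\label{thm:bound}
There are absolute constants $\delta_1,B_1>0$ such that, for each test function $\phi$:

{\rm(1).} $\CI_f(\phi)\ll\CE_f^{\delta_1}$ for all $f\in\CF_q$;

{\rm(2).} $\CI_f(\phi)\ll1/\log q$ for all but $O((\log q)^{B_1})$ forms $f\in\CF_q$.

Under the hypothesis of Theorem {\rm\ref{thm:sub}}, part {\rm(1)} holds with $\CE_f$ replaced by $q^{-\theta/3}$.
\end{thm}

\section{Review of Estimates for the Shimura Lift}\label{sec:f}

\subsection{Mass near the cusp}

The function $L(s,\ad f)$ has the classical zero-free region with no exceptional zero \cite{HL}. Hence $L_f\gg1/\log q$, and its logarithmic derivative is $O(\log q)$ on $[1,1+1/\log q]$. With Deligne's bound this gives
\[
L_f\asymp L(1+1/\log q,\ad f)\asymp\exp\sum_{p\leqslant q}\frac{\lambda(p)^2-1}p .
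\]
By \cite[Theorem 01]{HT}, we have $\sum_{n\leqslant x}\lambda(n)^2\ll x(\log2x)^{-1}\exp\sum_{p\leqslant x}\lambda(p)^2/p$ for $x\geqslant1$. Therefore
\begin{equation}\label{eq:lambda}
\sum_{n\leqslant x}\lambda(n)^2\ll xL_f\,(1+|\log(x/q)|)^3\qquad(x>0).
\end{equation}

\begin{lem}\label{lem:mass}
On $\CR_Y$ we have $\varphi=\sum_{n\geqslant1}\varphi_{n/q}$, and
\[
\int_{\CR_Y}|\varphi|^2\ll Y^{-1}(\log Y)^3 .
\]
For $Y\geqslant q$ this integral is also $O(e^{-Y/q})$. If $2\leqslant P\leqslant Y$, the terms with $p^2\mid n$ for some prime $p\in[P,2P]$, $p\neq q$, contribute $O(P^{-1}Y^{-1}(\log Y)^3)$ to it.
\end{lem}

\begin{proof}
The curve $Y_0(q)$ has two cusps, of widths $q$ and $1$. Up to sign, $f$ has the same coefficients at both. The narrow cusp contributes $O(e^{-Y})$. At the wide cusp, the term $n$ contributes
\[
\ll\frac{\lambda(n)^2}{qL_f}\Big(\frac{nY}q\Big)^{2k-1}e^{-2\pi nY/q}.
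\]
Now apply \eqref{eq:lambda}. For the last assertion use also $\lambda(p^2n)=\lambda(p^2)\lambda(n)-\lambda(p)\lambda(n/p)$.
\end{proof}

\subsection{Equidistribution of translates}

The next statement is the $L$-function half of \cite{HS,Nelson}, with a translate inserted.

\begin{prop}\label{prop:f}
There is an absolute $\delta_0>0$ with the following property. Let $N$ be prime to $q$. Let $b\in\prod_{p\mid N}H(\BQ_p)$ with $Nb$ integral, and let $\Psi\in C_c^\infty([H])$ be fixed by $K(N)$. Then
\[
\int_{[H]}\Psi(x)\varphi(xb)\overline{\varphi(x)}\,dx=\langle b\varphi,\varphi\rangle\int_{[H]}\Psi+O\big(N^A\|\Psi\|_A\,\CE_f\big).
\]
Under the hypothesis of Theorem {\rm\ref{thm:sub}}, we may replace $\CE_f$ by $q^{-\theta/3}$.
\end{prop}

\begin{proof}
The function $F(x)=\varphi(xb)\overline{\varphi(x)}$ decays rapidly and is fixed by $\mathrm{SO}_2(\BR)K(N^2)$. It extends to the adelic quotient of $\PGL_2$. We average $\Psi$ over the center and extend it by zero to the other components, at the cost of a power of $N$. We then expand the integral spectrally. Only forms of weight zero and level $N^2$ occur, and all of them are spherical at $q$.

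The constant function gives the main term. Nontrivial quadratic characters give nothing, because $f$ is not dihedral.

Let $\Phi$ be a unit vector in a cuspidal representation $\sigma$. Ichino's formula \cite{Ichino} writes $|\langle F,\Phi\rangle|^2$ as a constant times
\[
\frac{L^S(1/2,\sigma)\,L^S(1/2,\ad f\times\sigma)}{L^S(1,\ad\sigma)\,L^S(1,\ad f)^2}\prod_{v\in S}I_v,\qquad S=\{v\mid Nq\infty\}.
\]
Here $I_v$ is the integral of the product of the three local matrix coefficients. We have $I_q\ll1/q$ by \cite[\S4]{Nelson}. At the other places in $S$, two of the three representations are tempered and the third has exponent at most $7/64$. The standard bounds for matrix coefficients \cite{CHH} therefore show that the product of these $I_v$ is $O(N^A)$. By convexity and \cite{HL},
\[
\langle F,\Phi\rangle\ll(NC(\sigma))^A\,q^{-1/2}L_f^{-1}\,|L(1/2,\ad f\times\sigma)|^{1/2}.
\]
For an Eisenstein series induced from a unitary character $\chi$, the Rankin--Selberg unfolding gives in the same way the bound
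\[
(NC(\chi))^A\,q^{-1/2}L_f^{-1}\,|L(1/2,\ad f\otimes\chi)|.
\]

The conductors at $q$ of these two $L$-functions are $q^4$ and $q^2$. Soundararajan and Thorner \cite{ST} bound the central value of a standard or Rankin--Selberg $L$-function of conductor $C$ by $O(C^{1/4}(\log C)^{-\delta'})$, with $\delta'>0$ depending only on the degree. So each spectral coefficient of $F$ is at most $\CE_f$ times a power of $N$ and of the spectral parameter. We sum these bounds using Weyl's upper bound and the smoothness of $\Psi$. The last assertion follows from the same argument.
\end{proof}

\section{Hecke Operators and Amplification}\label{sec:amp}

\subsection{Hecke operators on $\CH$}

Fix $M$ divisible by $8$ and prime to $q$. For $n$ prime to $M$, let $T(n)$ be the operator on $\CH^{K(M)}$ given by the double coset of $\diag(n,n^{-1})$. We divide it by $n$ and multiply it by the usual root of unity that makes it self-adjoint. These operators are multiplicative in $n$, and
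\begin{equation}\label{eq:Hecke}
T(p)^2=T(p^2)+1+p^{-1},\qquad T(p)T(p^j)=T(p^{j+1})+T(p^{j-1})\quad(j\geqslant2).
\end{equation}
We use two facts from \cite{Gelbart}.
\begin{itemize}
\item[(1).] The genuine complementary series ends at the Weil representation, so $\|T(p)\|\leqslant p^{1/2}+p^{-1/2}$.
\item[(2).] The space $\CH^{K(M)}$ is the sum of a discrete part and of finitely many Eisenstein families. On a family with spectral parameter $t$, the operator $T(p)$ acts by $\eta(p)p^{it}+\overline\eta(p)p^{-it}$ for some Dirichlet character $\eta$.
\end{itemize}
For large $P$, let $\CP$ be the set of primes in $[P,2P]$ other than $q$.

\begin{lem}\label{lem:pieces}
Any smooth vector $u\in\CH^{K(M)}$ is a sum of smooth vectors in $\CH^{K(M)}$ whose norms add up to $O(\|u\|_A)$, and each of which has one of the following properties.

{\rm(1).} It is an eigenvector of all the $T(p)$.

{\rm(2).} Calling it $u^\circ$, for each $P$ there are smooth $u^{(j)}\in\CH^{K(M)}$ and scalars $|c_j(p)|\leqslant1$ with
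\[
T(p)u^\circ=\sum_jc_j(p)u^{(j)}\quad(p\in\CP),\qquad\sum_j\|u^{(j)}\|\leqslant6\|u^\circ\|.
\]
\end{lem}

\begin{proof}
Split the discrete part into irreducible constituents, and each Eisenstein family into windows $|t-t_0|\leqslant1$. The number of pieces grows polynomially with the Casimir eigenvalue, which gives the bound on the norms. On a window, write
\[
p^{\pm it}=(p/P)^{\pm it_0}\sum_{j\geqslant0}(\log(p/P))^j\cdot P^{\pm it}\frac{(\pm i(t-t_0))^j}{j!}.
\]
This gives (2), since $2e<6$.
\end{proof}

\subsection{The amplified bound}

\begin{prop}\label{prop:amp}
There is an absolute $\delta_2>0$ such that, for smooth $u,u'\in\CH^{K(M)}$ with $u'$ compactly supported,
\[
\int_{[H]}\varphi\,\overline{u'}\,w_qu\ll\CE_f^{\delta_2}\,\|u\|_A\|u'\|_{A,\infty}.
\]
\end{prop}

\begin{proof}
Assume $\|u'\|_{A,\infty}=1$ and put $v=\overline\varphi u'$. The integral is $\langle w_qu,v\rangle$, and $\|v\|\leqslant1$. By \eqref{eq:w} we may suppose that $\CE_f$ is small.

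Let $n$ be a product of at most four primes of $\CP$. Apply Proposition \ref{prop:f} to each coset $b$ in $T(n)$. The number $\langle b\varphi,\varphi\rangle$ is the same for all these cosets, and it is $O(1/n)$ by Deligne's bound. Since $\|T(n)\|\ll n^{1/2}$,
\[
\langle T(n)v,v\rangle\ll n^{-1}|\langle T(n)u',u'\rangle|+P^A\CE_f\ll n^{-1/2}+P^A\CE_f .
\]
Consider the Gram matrix of the vectors $T(p)v$ and $T(p^2)v$ for $p\in\CP$. By \eqref{eq:Hecke}, entries belonging to the same prime are $O(1+P^A\CE_f)$. All other entries are $O(1/P+P^A\CE_f)$. Take $P=\CE_f^{-1/(A+1)}$. The row sums are then $O(1)$, so for any scalars $|x_p|,|y_p|\leqslant1$,
\begin{equation}\label{eq:Gram}
\Big\|\frac1{\#\CP}\sum_{p\in\CP}\big(x_pT(p)+y_pT(p^2)\big)v\Big\|\ll(\#\CP)^{-1/2}.
\end{equation}

By Lemma \ref{lem:pieces}, it suffices to show that $\langle w_qu^\circ,v\rangle\ll(\#\CP)^{-1/2}\|u^\circ\|$ for each piece $u^\circ$.

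Suppose $u^\circ$ is an eigenvector. Then so is $w_qu^\circ$. By \eqref{eq:Hecke}, one of its eigenvalues under $T(p)$ and $T(p^2)$ is at least $1/2$ in absolute value. We apply \eqref{eq:Gram} with $x_p,y_p$ equal to the signs of these eigenvalues.

In the other case, \eqref{eq:Hecke} gives
\[
(1+p^{-1})\langle w_qu^\circ,v\rangle=\sum_jc_j(p)\langle w_qu^{(j)},T(p)v\rangle-\langle w_qu^\circ,T(p^2)v\rangle .
\]
We average over $p$ and apply \eqref{eq:Gram} and \eqref{eq:w} for each $j$.
\end{proof}

\subsection{A bound in the cusp}

High in the cusp we gain by multiplying frequencies by squares of primes. This device appears in the work of Soundararajan \cite{Sound} and of X.~Li \cite{Li}.

\begin{prop}\label{prop:cusp}
For smooth $u\in\CH^{K(M)}$ and $Y\geqslant4$, the constant term of $\varphi\cdot w_qu$ satisfies
\[
\int_{\CR_Y}|(\varphi\cdot w_qu)_0|\ll Y^{-1/2-1/17}\|u\|_A .
\]
\end{prop}

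\begin{proof}
We may assume that $Y$ is large. It suffices to prove the bound with $\|u\|$ on the right when $u$ is one of the pieces of Lemma \ref{lem:pieces}. Take $P=Y^{1/8}$. Call $n$ \emph{good} if $p^2\nmid n$ for all $p\in\CP$. We have
\[
(\varphi\cdot w_qu)_0=\sum_{n\geqslant1}\varphi_{n/q}\,(w_qu)_{-n/q}.
\]
By Lemma \ref{lem:mass} and \eqref{eq:w}, the $n$ that are not good contribute $O((PY)^{-1/2}(\log Y)^{2}\|u\|)$. The good $n$ satisfy the same bound once we prove
\begin{equation}\label{eq:good}
\sum_{n\text{ good}}\int_{\CR_Y}|(w_qu)_{-n/q}|^2\ll\frac{\|u\|^2}{\#\CP}.
\end{equation}

Let $t_p$ be a lift of $\diag(p,p^{-1})\in H(\BQ_p)$. Let $U$ be fixed by $H(\BZ_p)$, let $x$ have trivial component at $p$, and let $\alpha$ be $p$-integral. Up to a factor of modulus one in each term, the coset decomposition of $T(p)$ gives
\begin{align*}
(T(p)U)_\alpha(x)&=pU_\alpha(xt_p)+\leg\alpha pp^{-1/2}U_\alpha(x)\qquad\text{if }p^2\nmid\alpha,\\
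(T(p)U)_\alpha(xt_p)&=pU_\alpha(xt_p^2)+p^{-1}U_\alpha(x).
\end{align*}
Take $U=w_qu$. Use the first relation when $u$ is an eigenvector whose eigenvalue at $p$ exceeds $3$ in absolute value, and the second otherwise. We obtain functions $U^{(j)}$, independent of $p$, with $\sum_j\|U^{(j)}\|\ll\|u\|$ and
\begin{equation}\label{eq:inflate}
|U_\alpha(x)|\leqslant\sum_j\sum_{i=1,2}p^i|U^{(j)}_\alpha(xt_p^i)|\qquad(p\in\CP,\ \alpha=-n/q,\ n\text{ good}).
\end{equation}

Multiply $xt_p^i$ on the left by the rational matrix $\diag(p^{-i},p^i)$. This divides the height by $p^{2i}$ and multiplies the frequency by $p^{2i}$. Hence
\[
\int_{\CR_Y}p^{2i}|U^{(j)}_\alpha(xt_p^i)|^2dx=\int_{\CR_{Y/p^{2i}}}|U^{(j)}_{\alpha p^{2i}}|^2 ,
\]
where on the left we take representatives $x$ with trivial component at $p$. All the regions on the right lie at height greater than $1$. For fixed $i$, the integers $np^{2i}$ with $n$ good and $p\in\CP$ are distinct. So the sum of the right side over $n$ and $p$ is at most $\|U^{(j)}\|^2$. Minkowski's inequality, applied to \eqref{eq:inflate} in the variables $(x,n,p)$, now gives \eqref{eq:good}.
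\end{proof}

\section{Proof of Theorem \ref{thm:formula} and Theorem \ref{thm:bound}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:formula}}

We may take $W_{\rm fin}$ to be the indicator of a ball on which $\xi$ and $\xi+h$ have constant valuation and square class at each $p\mid2h$. We may also fix the class of $q$ modulo a large power of $2h$. Put
\[
h'=(-1)^kh,\qquad D=(-1)^kn,\qquad D'=D+qh'.
\]
Whether $D$ and $D'$ are discriminants does not depend on $n$. We assume they are, since otherwise the sum vanishes.

Write $D=D_0m_0^2m^2$ with $D_0$ fundamental, $m_0\mid(2h)^\infty$ and $(m,2h)=1$. Then $m_0$ is constant and $(m,qD')=1$. By Theorem \ref{thm:Kohnen}~(1), $c(|D|)=\beta\,c(|D_0|m^2)$ with $\beta\ll1$ independent of $n$. Lemma \ref{lem:Kohnen} gives
\begin{equation}\label{eq:step0}
\CS_f(h,W)=\frac{\beta\,C_k}{\|f\|\,q^{3/2}}\sum_{q\,\nmid\,n}W_1(n/q)W_{\rm fin}(n/q)\sum_{Q\in\mathcal Q_{DD'/m_0^2}/\Gamma_0(q)}\chi(Q)\,\mathrm{Per}(Q),
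\end{equation}
where $W_1(\xi)=m_0^{1/2}(\xi(\xi+h))^{-1/4}W_\infty(\xi)$.

Every form here has $m_0Q_2\equiv\pm D\pmod q$. Replacing $Q$ by $-Q$ multiplies both $\chi(Q)$ and $\mathrm{Per}(Q)$ by $(-1)^k$. So we keep only the forms with $m_0Q_2\equiv D$, and double the sum.

\subsubsection{From forms to matrices}
To the pair $(n,Q)$ attach
\[
\gamma=\frac1{qh'}\begin{pmatrix}D+D'-2m_0Q_2&-4m_0Q_3\\4m_0Q_1&D+D'+2m_0Q_2\end{pmatrix}\in H(\BQ).
\]
Its trace $\tau$ satisfies
\begin{equation}\label{eq:trace}
\tau-2=\frac{4D}{qh'}=\frac{4n}{qh},\qquad\tau+2=\frac{4D'}{qh'}.
\end{equation}
This map turns equivalence of forms into conjugation. It identifies the pairs having $W_{\rm fin}(n/q)\chi(Q)\neq0$ with the $\gamma\in H(\BQ)$ satisfying the following conditions:
\begin{itemize}
\item[(a).] $\tau>2$, and $\gamma$ is integral at all $p\nmid2hq$;
\item[(b).] $\gamma$ lies in a fixed compact open set $\mathcal C\subset\prod_{p\mid2h}H(\BQ_p)$;
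\item[(c).] $\gamma_1,\gamma_3,q\gamma_2\in\BZ_q$ and $q\gamma_4\in\BZ_q^\times$.
\end{itemize}
The set $\mathcal C$ is stable under conjugation by $\mathbf K_\Sigma=\prod_{p\mid2h}H(\BZ_p)$, and no component of an element of $\mathcal C$ has trace $\pm2$.

\subsubsection{The genus character as a metaplectic sign}
Suppose that $\gamma_3\in\BZ_q^\times$. For $p\notin\Sigma$, let $\epsilon_p=(\frac Dp)$ if $p\nmid D$, and $\epsilon_p=(\frac{D'}p)$ otherwise. We claim that
\begin{equation}\label{eq:genus}
\chi(Q)=\prod_{v\in\Sigma}(D,Q_1r_v)_v\prod_{p\notin\Sigma}\epsilon_p^{v_p(Q_1)}.
\end{equation}
Here $r_v$ is any unit represented by $Q$ over $\BZ_v$ if $v\mid D_0$, and $r_v=1$ otherwise.

Write $Q=eQ^0$ with $Q^0$ primitive, and let $Q^0$ represent an integer $r$ prime to $D$. By the product formula,
\[
\omega_{D_0}(Q^0)=\prod_{p\mid D_0}(D,r)_p=\prod_{p\mid D_0}(D,Q_1^0r)_p\prod_{v\,\nmid\,D_0}(D,Q_1^0)_v .
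\]
The number $Q_1^0r$ is a norm from $\BQ(\sqrt{DD'})$. So at a prime $p\mid D$ outside $\Sigma$, the local factor equals $(D',Q^0_1r)_p=\epsilon_p^{v_p(Q_1^0)}$. At the other primes outside $\Sigma$ it is visibly $\epsilon_p^{v_p(Q_1^0)}$. Passing from $\omega_{D_0}(Q^0)$ to $\chi(Q)$ introduces the factor $(\frac{D'}p)^{v_p(e)}$ for $p\mid m$ and $(\frac{D_0}p)^{v_p(e)}$ for $p\nmid m$. This proves \eqref{eq:genus}.

Now let $p\nmid2hq$ divide $\gamma_3$. Then $\gamma_4(\tau\pm2)\equiv(\gamma_4\pm1)^2\pmod p$, so \eqref{eq:trace} gives $(\frac{\gamma_4}p)=(\frac{qh'}p)\epsilon_p$. Using the product formula again,
\[
\prod_{p\,\nmid\,2hq}s_p(\gamma)=\leg{\gamma_3}q\prod_{v\in\Sigma}(qh',\gamma_3)_v\prod_{p\,\nmid\,2hq}\epsilon_p^{v_p(Q_1)} .
\]
There is exactly one class $j\bmod q$ with $\gamma n(j/q)\in H(\BZ_q)$, and it is given by $j\gamma_3\equiv-4D/h'$. For this $j$ we have $s_q(\gamma n(j/q))=1$. The factor at $q$ in \eqref{eq:genus} is $(\frac Dq)$. Hence
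\begin{equation}\label{eq:sign}
\chi(Q)=\varepsilon(\gamma)\leg jq\prod_{p\,\nmid\,2hq}s_p(\gamma),\qquad
\varepsilon(\gamma)=\leg{-h'}q\prod_{v\in\Sigma}(D,Q_1r_v)_v(qh',\gamma_3)_v .
\end{equation}
The real factor of $\varepsilon$ is constant, because $D$, $h'$ and $Q_1\gamma_3$ all have sign $(-1)^k$. Thus $\varepsilon$ is a fixed locally constant function on the part $\mathcal C'$ of $\mathcal C$ where every component of $\gamma_3$ is nonzero.

\subsubsection{The test function}
Every $\mathbf K_\Sigma$-orbit in $\mathcal C$ meets $\mathcal C'$. So we can choose $\nu\in C_c^\infty(\mathcal C')$ whose average over each such orbit is $1$. At the primes dividing $2h$, define $\phi(\gamma,\zeta)=\zeta\,\nu(\gamma)\varepsilon(\gamma)$.

At the real place, consider the set where $\tau>2$ and $\gamma_3\neq0$. There the section $\gamma\mapsto(\gamma,1)$ agrees with the conjugation invariant lift given by the exponential map. To see this, conjugate by some $n(x)$ to a lower triangular matrix with positive diagonal.

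Let $T$ be the diagonal torus of $H(\BR)$. Write $\gamma=x_\gamma\,\diag(\rho,\rho^{-1})\,x_\gamma^{-1}$ with $\rho>1$. The integral of $\varphi(x_\gamma tx)$ over $t\in T$, taken modulo the centralizer of $\gamma$ in $\Gamma_0(q)$, is a left $T$-invariant function of $x$ which is holomorphic of weight $2k$. Such functions form a line, spanned by the function $\Omega$ that corresponds to $z^{-k}$. With $\Omega$ suitably scaled, the integral equals $\mathrm{Per}(Q)\,\Omega(x)$.

Choose $\omega\in C_c^\infty(T\backslash H(\BR))$ with $\int\omega\,\Omega=1$, supported where $x^{-1}\diag(\rho,\rho^{-1})x$ has nonzero lower left entry. Define
\[
\phi_\infty\big(x^{-1}\diag(\rho,\rho^{-1})x,\zeta\big)=\zeta\,W_1\big(h(\rho+\rho^{-1}-2)/4\big)\,\omega(x),
\]
and $\phi_\infty=0$ elsewhere. This completes the definition of $\phi$.

\subsubsection{Unfolding}
Take $M$ to be a large power of $2h$, and let $\Gamma=\Gamma(Mq^2)$. By strong approximation, $\CI_f(\phi)$ is the mean value over $x\in\Gamma\backslash H(\BR)$ of
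\[
q^{-1/2}\varphi(x)\sum_{\gamma\in H(\BQ)}\sum_{j\bmod q}\leg jq\phi\big(x^{-1}\gamma x\,n(j/q)_q\big).
\]
Write $\CI_f(\phi)=\CI'+\CI''$, according as $\gamma_3$ is or is not a unit at $q$.

The matrices in $\CI'$ satisfy (a), (b) and (c). By \eqref{eq:sign}, each occurs with the factor $\chi(Q)\nu(\gamma)$, apart from the real one. Under conjugation by the Iwahori subgroup at $q$, the entry $\gamma_3$ of a matrix satisfying (c) runs uniformly over the classes modulo $q$. Also $\Gamma_0(q)$ is dense in the product of this subgroup and $\mathbf K_\Sigma$. So, on averaging over $\Gamma\backslash\Gamma_0(q)$, the cutoff $\nu(\gamma)1_{q\nmid\gamma_3}$ is replaced by $1-1/q$. Unfolding the conjugacy classes now gives
\[
\CI'=C\,\frac{1-1/q}{(q+1)\sqrt q}\sum_{q\,\nmid\,n}W_1(n/q)W_{\rm fin}(n/q)\sum_{m_0Q_2\equiv D}\chi(Q)\,\mathrm{Per}(Q),
\]
with a nonzero constant $C$ independent of $q$. Comparing with \eqref{eq:step0}, we get $\CS_f(h,W)\ll L_f^{-1/2}|\CI'|$.

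The matrices in $\CI''$ have $\gamma_1,q\gamma_2,\gamma_3/q,\gamma_4\in\BZ_q$. After conjugation by $\diag(q,1)$ they have bounded denominators. Let $z\in\BH$ be the image of $x$, and let $\mathrm{ht}(z)$ be the largest imaginary part in $\SL_2(\BZ)z$. The number of these matrices that contribute at $x$ is then $O(\mathrm{ht}(qz))$. Since $|\varphi|$ is invariant under the Fricke involution, Lemma \ref{lem:mass} gives
\[
\CI''\ll q^{-1/2}\int_{[H]}|\varphi|\,\mathrm{ht}\ll q^{-1/2}\Big(1+\sum_{Y=4,8,\ldots}\Big(Y\int_{\CR_Y}|\varphi|^2\Big)^{1/2}\Big)\ll q^{-1/3}.
\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:bound}}

Choose $M$ so that $\phi$ is bi-invariant under $K(M)$. Take a smooth partition of unity $1=\sum\rho_Y$ on $[H]$, over $Y=2,4,8,\ldots$. Here $\rho_2$ has compact support, and for $Y\geqslant4$ the function $\rho_Y$ is supported in $\CR_Y$ and is a fixed function of $y/Y$. Let $\CI_Y$ be the integral \eqref{eq:I} with $\rho_Y(x)$ inserted.

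We use the following standard fact. A smooth function of two variables, supported at height $O(Y)$ in both, can be written as $\sum_j\overline{u_j'(x)}u_j(x')$, where $\sum_j\|u'_j\|_{A,\infty}\|u_j\|_A$ is bounded by a power of $Y$ times finitely many sup norms of its derivatives. It follows from Fourier expansion in coordinate charts.

Applying this to $\rho_Y(x)K_\phi(x,x')$, we get from Proposition \ref{prop:amp} and \eqref{eq:w} that
\begin{equation}\label{eq:low}
\CI_Y\ll Y^A\CE_f^{\delta_2},\qquad\CI_Y=\int_{[H]}\varphi\,k_Y\quad\text{with }\|k_Y\|\ll Y^A .
\end{equation}
Here $k_Y=\sum_j\overline{u_j'}\,w_qu_j$ does not depend on $f$.

For large $Y$ and $x\in\CR_Y$, the function $K_\phi(x,\cdot)$ is supported at height $\asymp Y$, and only upper triangular $\gamma$ contribute there. Apply Poisson summation over the unipotent subgroup. The nonzero frequencies are $O(Y^{-N})$ for every $N$, together with their derivatives. By the fact above and \eqref{eq:w}, they contribute $O(1/Y)$ to $\CI_Y$. The zero frequency is
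\[
\Phi(x,x')=\sum_{r\in\BQ^\times}\int_\BA\phi\big(x^{-1}\diag(r,r^{-1})n(t)x'\big)dt,
\]
and it satisfies $\Phi(a(Y)x,a(Y)x')=Y\Phi(x,x')$. Separating variables once, at $Y=1$, we obtain
\[
\rho_Y(x)\Phi(x,x')=Y\sum_j\overline{u_j'(x)}u_j(x'),\qquad\sum_j\|u_j'\|_\infty\|u_j\|_A\ll Y^{-1/2}.
\]
Each $u'_j$ is supported in $\CR_Y$ and is independent of the coordinate $t$. Proposition \ref{prop:cusp} therefore gives
\begin{equation}\label{eq:high}
\CI_Y\ll Y^{-1/17}.
\end{equation}

For part (1), use \eqref{eq:low} when $Y\leqslant\CE_f^{-\delta_2/2A}$ and \eqref{eq:high} otherwise. The proof uses $\CE_f$ only through Proposition \ref{prop:f}, which gives the last assertion of the theorem as well.

For part (2), the terms with $Y>(\log q)^{17}$ contribute $O(1/\log q)$ by \eqref{eq:high}. The functions $\varphi_f$ are orthonormal. So Bessel's inequality and \eqref{eq:low} give
\[
\sum_{f\in\CF_q}\Big|\sum_{Y\leqslant(\log q)^{17}}\CI_Y\Big|^2\ll(\log q)^{34A}.
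\]
This proves (2) with $B_1=34A+2$. \qed

\section{Escape of Mass and Equidistribution}\label{sec:QUE}

By Theorem \ref{thm:Kohnen}~(2), the density of $\mu_f$ with respect to $\mu$ is
\begin{equation}\label{eq:density}
\frac1{q+1}\Big(G^*(z)+\sum_{j\bmod q}G\Big(\frac{z+j}q\Big)\Big),\qquad G=y^\kappa|g|^2,\quad G^*=y^\kappa|g^*|^2 .
\end{equation}
The strip $0\leqslant\mathrm{Re}\,z<1$, $y\geqslant1/X$ covers $Y_0(4q)$ at most $O(1+X/q)$ times. Integrating $G$ and $G^*$ over it gives
\begin{equation}\label{eq:meansq}
\sum_{n\leqslant X}\big(c(n)^2+c(qn)^2\big)\ll q+X .
\end{equation}

\subsection{No escape of mass}

We adapt an argument of Soundararajan \cite{Sound}.

\begin{lem}\label{lem:escape}
Let $b(n)$ be either $c(n)$ or $c(qn)$. For $Y\geqslant1$,
\[
F(Y):=\frac1q\sum_{n\leqslant q/Y}|b(n)|^2\ll Y^{-1/8}.
\]
\end{lem}

\begin{proof}
Choose $Y\in[1,q]$ at which $Z=Y^{1/8}F(Y)$ is largest. We must bound $Z$. By \eqref{eq:meansq} we may assume that $Z\geqslant1$ and that $Y$ is large.

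For a prime $p\in[Y^{1/4}/2,Y^{1/4}]$, put $j=1$ if $|\lambda(p)|\geqslant1/2$ and $j=2$ otherwise. Let $\CP$ be a set containing at least half of these primes, on which $j$ is constant. Put $r=2/j$.

If $p^2\nmid n$, then $b(np^{2e})=\beta_eb(n)$, where
\[
\beta_0=1,\qquad\beta_1=\lambda(p)+O(p^{-1/2}),\qquad\beta_{e+1}=\lambda(p)\beta_e-\beta_{e-1}.
\]
In particular $|\beta_j|\geqslant1/4$. This has two consequences for $p\in\CP$.
\begin{itemize}
\item[(a).] If $p^{2j}\nmid n$, there is $1\leqslant i\leqslant j$ with $p^{2j}\mid np^{2i}$ and $|b(n)|\ll|b(np^{2i})|$.
\item[(b).] If $p^{2j}\mid n$, then $|b(n)|\ll|b(n/p^{2j})|+|b(n/p^{2j+2})|$, where $b$ vanishes off the integers.
\end{itemize}

Let $1\leqslant m\leqslant\#\CP/2$. Split $F(Y)=F_1+F_2$, where $F_1$ runs over those $n$ divisible by $p^{2j}$ for fewer than $m$ primes of $\CP$.

For such an $n$, apply (a) at $r$ different primes. This can be done in $\gg(\#\CP)^r$ ways. It produces integers up to $q$, each at most $O(m^r)$ times. So \eqref{eq:meansq} gives $F_1\ll(m/\#\CP)^r$.

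For the other $n$, apply (b) at $m$ primes. By the choice of $Y$, with an absolute constant $C$,
\[
F_2\leqslant\binom{\#\CP}mC^mF\big(Y(Y^{1/r}/16)^m\big)\leqslant\Big(\frac{6C\,\#\CP}{m\,Y^{1/8r}}\Big)^mF(Y).
\]

Take $m=\lfloor c_0\,\#\CP\,F(Y)^{1/r}\rfloor$, with $c_0>0$ a constant so small that $m\leqslant\#\CP/2$ and $F_1\leqslant F(Y)/2$. We have $m\geqslant1$, since $F(Y)\geqslant Y^{-1/8}$ and $\#\CP\gg Y^{1/4}/\log Y$. Then $F_2\geqslant F(Y)/2$, and the last display gives $1/2\leqslant(C'Z^{-1/r})^m$ for a constant $C'$. Hence $Z\ll1$.
\end{proof}

By the lemma, \eqref{eq:density} and \eqref{eq:meansq}, the region $y>Y$ at the cusp $\infty$ of $Y_0(4)$ has $\mu_f$-measure $O(Y^{-1/8})$. At the other two cusps, $g$ and $g^*$ are replaced by translates at the place $2$. These have the same norm and the same Whittaker functions at odd primes. So their coefficients satisfy \eqref{eq:meansq}, (a) and (b), and the same proof applies. Thus \emph{the measures $\mu_f$ form a tight family}.

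\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:sub}}

Theorems \ref{thm:formula} and \ref{thm:bound}~(1) give
\[
\CS_f(h,W)\ll L_f^{-1/2-\delta_1}(\log q)^{-\delta_0\delta_1}+L_f^{-1/2}q^{-1/3}.
\]
This tends to zero if $L_f\geqslant(\log q)^{-\delta}$, with $\delta=\delta_0\delta_1/(1+2\delta_1)$. Since $L_f\gg1/\log q$, the sum also tends to zero for all $f$ under the hypothesis of Theorem \ref{thm:sub}.

By Theorem \ref{thm:bound}~(2), the sum is $O((\log q)^{-1/2})$ outside a set of $O((\log q)^{B_1})$ forms. List countably many pairs $(h,W)$ such that, for each $h$, every weight is a uniform limit of listed ones with supports in a common compact set. Let $\mathcal X_q$ be the union of the exceptional sets of the first $J(q)$ pairs, where $J(q)\to\infty$ so slowly that $\#\mathcal X_q\ll(\log q)^{B_1+1}$. In view of \eqref{eq:meansq}, along any sequence allowed in either theorem we now have
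\begin{equation}\label{eq:zero}
\CS_f(h,W)\to0\qquad\text{for all $h$ and all weights $W$}.
\end{equation}

Lemma \ref{lem:escape} and \eqref{eq:meansq} give $c(qn)^2\ll q^{7/8}n$. So the term $G^*/(q+1)$ in \eqref{eq:density} tends to zero locally uniformly. The $h$-th Fourier coefficient of the remaining part is
\[
\frac{y^\kappa}{q+1}\sum_{n\geqslant1}c(n)c(n+qh)\,(\xi(\xi+h))^{(\kappa-1)/2}e^{-2\pi(2\xi+h)y},\qquad\xi=n/q .
\]
The terms with $q\mid n$ tend to zero by the same bound. By \eqref{eq:meansq}, the terms with $\xi$ very small or very large contribute arbitrarily little, uniformly in $f$.

The same is true of the terms in which $n$ or $n+qh$ is divisible by a high power of a prime $p\mid2h$. Indeed, by Theorem \ref{thm:Kohnen}~(1), removing the largest admissible factor $p^{2e}$ from the index costs a factor $O(e+1)$. By Lemma \ref{lem:escape}, the indices $n\ll q$ with a given $e$ therefore carry $O(q(e+1)^2p^{-e/4})$ of the sum of $c(n)^2$.

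What remains is a sum $\CS_f(h,W)$. So by \eqref{eq:zero}, every nonzero Fourier coefficient of \eqref{eq:density} tends to zero. These coefficients are also bounded locally uniformly in $y$.

Let $\nu$ be a weak limit of the $\mu_f$, lifted to $\BH$. Its nonzero Fourier coefficients vanish, so it is invariant under all real translations. It is also invariant under $\Gamma_0(4)$, and these two groups generate $\SL_2(\BR)$. Hence $\nu$ is a multiple of $\mu$. By tightness, $\nu=\mu$. \qed

\end{document}
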